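# The Euler–Poincaré multiplicity formula for Galois pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beuzart-Plessis expressed the multiplicity of a square-integrable representation for a $p$-adic Galois pair as an elliptic integral of its character. We prove that, for every representation of finite length, this integral equals the Euler characteristic of the corresponding Ext groups, as conjectured by Wan following Prasad. The proof applies to all coregular symmetric pairs. We also prove that higher Ext groups vanish for square-integrable representations on every tempered symmetric pair. There is no restriction on the residue characteristic.

## 1. Introduction

Let $F/\mathbb Q_p$ be a finite extension. Bold letters denote algebraic groups over $F$, and ordinary letters their $F$-points. A *symmetric pair* consists of a connected reductive group $\mathbf G$, an involution $\theta$, and a subgroup $(\mathbf G^\theta)^\circ\subset\mathbf H\subset\mathbf G^\theta$. It is a *Galois pair* if $\mathbf G=R_{E/F}\mathbf H_E$ for a quadratic extension $E/F$, with the Galois involution.

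Let $\mathbf Z$ be the maximal split central torus of $\mathbf G$, and put $\mathbf A=(\mathbf Z\cap\mathbf H)^\circ$. Throughout, $\chi$ is a smooth character of $H$, and $\pi$ is a smooth complex representation of $G$ of finite length on which $A$ acts by $\chi$. Working with smooth representations of $H/A$, put

$$\operatorname{Ext}^i(\pi,\chi)=\operatorname{Ext}^i_{H/A}(\pi\otimes\chi^{-1},\mathbb C),\qquad \operatorname{EP}(\pi,\chi)=\sum_i(-1)^i\dim\operatorname{Ext}^i(\pi,\chi).$$

These spaces are finite-dimensional ([AS], or Theorem C below). The usual multiplicity is $m(\pi,\chi)=\dim\operatorname{Ext}^0(\pi,\chi)$.

Let $\Theta_\pi$ be the Harish-Chandra character, and let $D^G,D^H$ be the absolute values of the Weyl discriminants. The pair is *coregular* [BW] if $\mathbf H$ is connected, contains regular semisimple elements of $\mathbf G$, and $(D^H)^2/D^G$ is locally bounded on $H$. In that case define

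$$m_{\rm geom}(\pi,\chi)=\sum_T|W(H,T)|^{-1}\int_{T/A}D^H(t)\,\Theta_\pi(t)\,\chi(t)^{-1}\,dt .$$

Here $T$ runs over the conjugacy classes of maximal tori of $H$ with $T/A$ compact, and $T/A$ has volume 1.

The pair is *tempered* if $\int_{H/A}\Xi(h)\bar\sigma(h)^{-r}dh<\infty$ for some $r$. Here $\Xi$ is Harish-Chandra's function on $G$, and $\bar\sigma$ is a log-norm on $G/Z$. Galois pairs are tempered [GO]. They are also coregular, because $D^G=(D^H)^2$ on $H$.

### Previous results

Beuzart-Plessis [BP, Theorem 3] proved $m=m_{\rm geom}$ for Galois pairs and essentially square-integrable $\pi$. Beuzart-Plessis and Wan [BW] extended this to coregular symmetric pairs and their Whittaker inductions. Their result assumes that $\pi$ is supercuspidal, or that $\pi$ is square-integrable and the pair is tempered.

The equality $m=m_{\rm geom}$ can fail even for tempered $\pi$. For $(\mathrm{GL}_2(E),\mathrm{GL}_2(F))$, take distinct characters $\mu_1,\mu_2$ of $E^\times/F^\times$. The principal series $\mu_1\times\mu_2$ has an invariant form, given by integration over $\mathbb P^1(F)$, whereas $m_{\rm geom}=\int\mu_1\mu_2^{-1}=0$.

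Following Prasad [Pr], Wan [Wan, Conjecture 6.5] conjectured that $\operatorname{EP}=m_{\rm geom}$ for all $\pi$ of finite length. A companion expectation, stated in [Y, §1.1], is that higher Ext groups vanish for square-integrable representations on tempered pairs.

For Galois pairs, the only family for which I know these statements to have been proved is $(\mathrm{GL}_n(E),\mathrm{GL}_n(F))$, due to Yang [Y]. Yang also treated linear periods, and reduced the formula for $(\mathrm{GL}_{2n},\mathrm{Sp}_{2n})$ to discrete series, leaving that case open for $n>1$. Other known cases include the group case [SS, Me] and the Gan–Gross–Prasad models [Ch].

### New results

**Theorem A.** *For every coregular symmetric pair, in particular for every Galois pair, and for every $\pi$ of finite length,*
$$\operatorname{EP}(\pi,\chi)=m_{\rm geom}(\pi,\chi).$$

**Theorem B.** *Let $(G,H)$ be any tempered symmetric pair. Suppose that $\pi$ is irreducible, unitary and square-integrable modulo the centre, and that $\chi$ is unitary. Then $\operatorname{Ext}^i(\pi,\chi)=0$ for all $i>0$.*

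For Galois pairs, Theorem B covers all essentially square-integrable $\pi$ and all compatible $\chi$. Indeed, twist both by the positive character of $G$ that makes $\pi$ unitary. Then $\chi$ is unitary on $A$, which is the split centre of $H$, so $\chi$ is unitary. Thus Theorems A and B contain [BP, Theorem 3].

Both theorems rest on a result valid for all symmetric pairs. Let $\mathcal B$ be the reduced Bruhat–Tits building of $G$, barycentrically subdivided, and put $Y=\mathcal B^\theta$. Let $U_x=\exp\mathfrak g_{x,n+}$, where $\mathfrak g_{x,r}$ is the Moy–Prasad filtration.

**Theorem C.** *For any symmetric pair, $H$ has finitely many orbits of simplices in $Y$. Given $\pi$ and $\chi$, for all large integers $n$ the groups $\operatorname{Ext}^\bullet(\pi,\chi)$ are the cohomology of the finite-dimensional simplicial cochain complex*
$$\bigoplus_{\tau\in H\backslash Y,\ \dim\tau=\bullet}\operatorname{Hom}_{H_\tau}(\pi^{U_\tau},\chi).$$

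Theorem A settles the case $(\mathrm{GL}_{2n},\mathrm{Sp}_{2n})$ left open in [Y], since this pair is coregular [BW]. It also extends [BP, Theorem 1] beyond square-integrable representations.

**Corollary.** *Let $(G,H)$ and $(G',H')$ be the Galois pairs attached to $E/F$ and to inner forms $\mathbf H,\mathbf H'$. Let $\chi,\chi'$ be corresponding characters of Galois type. Let $\Pi,\Pi'$ be any stable virtual representations that are transfers of each other, with the split centres of $H,H'$ acting by $\chi,\chi'$. Then $\operatorname{EP}(\Pi,\chi)=\operatorname{EP}(\Pi',\chi')$.*

*Proof.* The proof of [BP, Theorem 5.3.1] shows that $m_{\rm geom}(\Pi,\chi)=m_{\rm geom}(\Pi',\chi')$, using only stability and transfer. Apply Theorem A. ∎

For non-coregular pairs, Wan's conjecture involves germs at singular elements. We do not prove it in that generality.

### Method

We use resolutions of Schneider–Stuhler type [SS, MS1] instead of a local trace formula. Buildings have previously been used to study distinction of the Steinberg representation; see [Br, WZ].

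The new observation is that moving $x\in\mathcal B$ towards the midpoint of $[x,\theta x]$ is compatible with the coefficient system after taking $H$-coinvariants (§3). This gives a sequence of functions on $H/A$, modelled on Kottwitz's Euler–Poincaré function [Ko], each of which has integral $\operatorname{EP}(\pi,\chi)$. In §§4–5 we pass to the limit in their orbital integrals. In §6 we combine the same retraction with a theorem of Meyer to prove Theorem B.

## 2. Resolutions on the building

Give $\mathcal B$ a CAT(0) metric invariant under $G$ and $\theta$. *Facets* refer to the original polysimplicial structure. *Simplices* are open simplices of the barycentric subdivision. Their vertices are ordered by the dimensions of the corresponding facets. Hence simplices have canonical orientations, and an automorphism that stabilises a simplex fixes it pointwise. Subscripts on $G$ and $H$ denote stabilisers.

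The *hull* of two points is the intersection of all apartments containing them. A union of closed facets is *combinatorially convex* if it contains the hull of any two of its points. It is then geodesically convex.

Normalise the valuation by $\operatorname{val}(p)=1$. The Moy–Prasad lattices [MP, KP] are equivariant under $G$ and $\theta$, and satisfy $p\mathfrak g_{x,r}=\mathfrak g_{x,r+1}$. In an apartment with a chosen origin,

$$\mathfrak g_{x,r}=\bigoplus_\alpha\mathfrak g_{\alpha,\,r-\alpha(x)}. \tag{1}$$

Here $\alpha$ runs over the relative roots and $0$, and $\mathfrak g_{\alpha,\bullet}$ is a decreasing filtration of the weight space by lattices. For integral $r$, the summands jump only along walls.

For an integer $n$, put $L_x=\mathfrak g_{x,n+}$. Formula (1), applied to each weight space, gives the following.

* **(L1)** The lattices $L_x$ and $\mathfrak g_{x,0}$ depend only on the facet of $x$. On passing to a face, the first decreases and the second increases. Moreover, $L_x$ is the sum of the lattices attached to the vertices of that facet.
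* **(L2)** If $z$ is in the hull of $x,y$, then $L_z=(L_z\cap L_x)+(L_z\cap L_y)$ and $\mathfrak g_{x,0}\cap\mathfrak g_{y,0}\subset\mathfrak g_{z,0}$.
* **(L3)** If $z\in[x,y]$, then $L_x\cap L_y\subset L_z$.

For (L2), note that every closed half-apartment containing $x$ and $y$ contains $z$.

There are finitely many $G$-orbits of facets. We may therefore take $n$ so large that, for all $x$:

* $[L_x,L_x]\subset p^2L_x$;
* $\exp$ is defined and injective on $L_x$, and obeys the Campbell–Hausdorff formula;
* the compact open subgroup $U_x=\exp L_x$ fixes the closed facet of $x$ pointwise;
* $\pi^{U_x}$ generates $\pi$.

Use the norm on $\mathfrak g$ whose ball of radius $p^{-j}$ is $p^jL_x$. For a tuple $X=(X_1,\dots,X_k)$ in $L_x$, write $\exp X_1\cdots\exp X_k=\exp(\sum X_i+\beta(X))$. The Campbell–Hausdorff coefficients in degree $j$ have valuation at least $-(j-1)/(p-1)$. Hence $\beta(0)=0$ and

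$$\|\beta(X)-\beta(X')\|\le p^{-1}\max(\|X\|,\|X'\|)\,\|X-X'\|. \tag{2}$$

**Lemma 2.1.** *If $L_x=M_1+\dots+M_k$ for $\mathbb Z_p$-submodules $M_i$, then $U_x=\exp M_1\cdots\exp M_k$.*

*Proof.* Choose a $\mathbb Z_p$-linear section $s$ of $\bigoplus M_i\to L_x$. By (2) and the contraction principle, $w\mapsto w+\beta(s(w))$ is a bijection of $L_x$. ∎

Write $e_J$ for averaging over a compact group $J$, and put $e_x=e_{U_x}$. If $J=J_1J_2$ for closed subgroups $J_1,J_2$, then $e_J=e_{J_1}e_{J_2}$.

A *coefficient system* will be a family of subspaces $M_\sigma$ of a fixed vector space, with $M_\sigma\subset M_\tau$ whenever $\tau$ is a face of $\sigma$. Its chain complex on a subcomplex $\Omega$ is $C_i(\Omega;M_\bullet)=\bigoplus_{\sigma\subset\Omega,\ \dim\sigma=i}M_\sigma$, with the usual boundary map.

**Proposition 2.2.** *If $\Sigma\subset\mathcal B$ is combinatorially convex, then $C_\bullet(\Sigma;\pi^{U_\bullet})$ is a resolution of $\sum_{x\in\Sigma}\pi^{U_x}$. In particular, $C_\bullet(\mathcal B;\pi^{U_\bullet})$ resolves $\pi$.*

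*Proof.* We use [MS1, Theorem 2.4]. Suppose that idempotents $e_x$, attached equivariantly to the original vertices, satisfy:

1. $e_x$ and $e_y$ commute if $x,y$ lie in a common closed facet;
2. $e_xe_ze_y=e_xe_y$ if $z$ lies in the hull of $x,y$.

Assign to each facet the image of the product of its vertex idempotents. The theorem states that the resulting cellular complex on $\Sigma$ resolves $\sum_x e_x\pi$, the sum being over the vertices of $\Sigma$.

By (L1) and Lemma 2.1, $U_z$ is the product of the groups attached to the vertices of its facet. These are normal in $U_z$, because $U_z$ fixes those vertices. This proves condition 1 and shows that the product of the vertex idempotents is $e_z$. In condition 2, (L2) and Lemma 2.1 give $e_z=e_{U_z\cap U_x}e_{U_z\cap U_y}$, which suffices. Finally, barycentric subdivision does not change homology. ∎

## 3. Retraction to the fixed locus

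Let $\operatorname{mid}(x)$ be the midpoint of $[x,\theta x]$. The map $\operatorname{mid}$ is an $H$-equivariant, 1-Lipschitz retraction onto the convex subcomplex $Y$. The map $H/A\to G/Z$ is proper, so $H_x/A$ is compact for every $x\in\mathcal B$.

**Lemma 3.1.** *There are finitely many $H$-orbits of simplices in $Y$.*

*Proof.* The group $G_{\rm ad}=\mathbf G_{\rm ad}(F)$ has finitely many orbits of simplices in $\mathcal B$, with compact open stabilisers. Fix $\sigma\subset Y$, with stabiliser $K$ in $G_{\rm ad}$. Then $g\sigma\subset Y$ exactly when $g^{-1}\theta(g)\in K$. The $G_{\rm ad}^\theta$-orbits of such simplices therefore inject into the orbits of $K$ on the compact set
$$\{c\in K:c\,\theta(c)=1\},\qquad k\cdot c=kc\,\theta(k)^{-1}.$$

If $c$ and $c'=\exp(X)c$ lie in this set, with $X$ small, then $\operatorname{Ad}(c)\theta X=-X$. Hence $c'=k\cdot c$ for $k=\exp(X/2)$. The orbits are thus open, and so finite in number.

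Finally, $\mathbf H\to\mathbf G_{\rm ad}^\theta$ is surjective on Lie algebras. By finiteness of Galois cohomology over $F$, the image of $H$ has finite index in $G_{\rm ad}^\theta$. ∎

Put $N=\ker\chi$. By (L3), $\mathfrak h\cap L_z\subset L_z\cap L_{\theta z}\subset L_{\operatorname{mid}(z)}$. By Lemma 3.1, we can therefore enlarge $n$ so that
$$\exp(\mathfrak h\cap L_z)\subset N\qquad\text{for all }z\in\mathcal B.$$
Fix any such $n$ from now on.

**Lemma 3.2.** *If $z\in[x,\operatorname{mid}(x)]$, then $U_z=(N\cap U_z)(U_z\cap U_x)$.*

*Proof.* The points $x,z,\theta z,\theta x$ lie in this order on a segment. By (L2),
$$L_z=(L_z\cap L_x)+(L_z\cap L_{\theta x}).$$
Let $X\in L_z\cap L_{\theta x}$. By (L3), $X\in L_{\theta z}$, and so $\theta X\in L_z\cap L_x$. Writing $X=(X+\theta X)-\theta X$, we obtain
$$L_z=(\mathfrak h\cap L_z)+(L_z\cap L_x).$$
Apply Lemma 2.1. ∎

Put $V=\pi|_H\otimes\chi^{-1}$, and let $V_x\subset V$ be the subspace $\pi^{U_x}$. Let $V(H_x)$ be the span of all $hv-v$ with $h\in H_x$ and $v\in V$. Define a second $H$-equivariant coefficient system by
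$$\widetilde V_x=V_x+V(H_x).$$

Coinvariants under the compact group $H_x/A$ are exact. Thus $(V_x)_{H_x}$ and $(\widetilde V_x)_{H_x}$ both identify with the image of $V_x$ in $V_{H_x}$. For every $H$-stable subcomplex $\Omega$, it follows that

$$C_\bullet(\Omega;V_\bullet)_H=C_\bullet(\Omega;\widetilde V_\bullet)_H. \tag{3}$$

Let $z\in[x,\operatorname{mid}(x)]$ and $v\in V_x$. Lemma 3.2 gives $e_zv=e_{N\cap U_z}v$. Also $H_x\subset H_z$, since $H_x$ fixes both $x$ and $\theta x$. Therefore

$$v-e_zv\in V(H_z),\qquad \widetilde V_x\subset\widetilde V_z. \tag{4}$$

**Proposition 3.3.** *Let $\Omega\supset Y$ be an $H$-stable subcomplex containing $[x,\operatorname{mid}(x)]$ for every $x\in\Omega$. Then*
$$C_\bullet(Y;V_\bullet)_H\longrightarrow C_\bullet(\Omega;V_\bullet)_H$$
*is a quasi-isomorphism. The dual of the $i$-th homology of either complex is $\operatorname{Ext}^i(\pi,\chi)$.*

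*Proof.* For a simplex $\sigma\subset\Omega$, put
$$\Omega(\sigma)=\{x\in\Omega:\widetilde V_x\supset\widetilde V_\sigma\}.$$
This is a subcomplex containing $\sigma$, and $\Omega(\tau)\subset\Omega(\sigma)$ for every face $\tau$ of $\sigma$. By (4), the geodesic homotopy from the identity to $\operatorname{mid}$ preserves $\Omega(\sigma)$. Hence the relative complex $C_\bullet(\Omega(\sigma),\Omega(\sigma)\cap Y;\mathbb Z)$ is exact.

By induction on dimension, choose for each $\sigma\not\subset Y$ a chain $\eta(\sigma)$ in this complex with
$$\partial\eta(\sigma)=\sigma-\eta(\partial\sigma).$$
This is possible because, by induction, the right side is a cycle in that complex. By the definition of $\Omega(\sigma)$, the map $\sigma\otimes v\mapsto\eta(\sigma)\otimes v$ is a well-defined contracting homotopy of $C_\bullet(\Omega,Y;\widetilde V_\bullet)$.

The terms of this bounded exact complex are sums of representations compactly induced from compact open subgroups of $H/A$. They are projective, so the complex remains exact on taking $H$-coinvariants. With (3), this proves the first assertion.

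For the second, take $\Omega=\mathcal B$. By Proposition 2.2, $C_\bullet(\mathcal B;V_\bullet)$ is a projective resolution of $V$ over $H/A$. ∎

Lemma 3.1 and Proposition 3.3 prove Theorem C.

## 4. Characters as traces on finite subcomplexes

For an integer $R\ge1$ and $y\in\mathcal B$, define
$$\Sigma_R(y)=\{x:\mathfrak g_{y,R+}\subset\mathfrak g_{x,0}\},\qquad \pi_R(y)=\sum_{x\in\Sigma_R(y)}\pi^{U_x}.$$
Both depend only on the facet of $y$ and are $G_y$-stable. In an apartment containing $x$ and $y$, formula (1) gives

$$\max_\alpha|\alpha(x-y)|\le R\ \Longrightarrow\ x\in\Sigma_R(y)\ \Longrightarrow\ \max_\alpha|\alpha(x-y)|\le R+1. \tag{5}$$

By (L1), (L2) and (5), $\Sigma_R(y)$ is a finite combinatorially convex subcomplex. So is $\{y:x\in\Sigma_R(y)\}$ for fixed $x$. Proposition 2.2 gives, for $g\in G_y$,

$$\operatorname{tr}(g\mid\pi_R(y))=\sum_{\sigma\subset\Sigma_R(y),\ g\sigma=\sigma}(-1)^{\dim\sigma}\operatorname{tr}(g\mid\pi^{U_\sigma}). \tag{6}$$

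We need to know, uniformly in $g$ and $y$, when this trace equals $\Theta_\pi(g)$. The next two lemmas adapt ideas from [BKV] and [MS2].

**Lemma 4.1.** *There is $c_1\ge1$ such that $\pi^{\exp(p^jL_y)}\subset\pi_R(y)$ whenever $j\ge1$ and $R\ge c_1j$.*

*Proof.* Put $J=\exp(p^jL_y)$. It suffices to show that $e_Jv\in\pi_R(y)$ for all $x$ and all $v\in\pi^{U_x}$.

Choose an apartment containing $x$ and $y$, with origin $y$, and simple roots $\alpha_i$ with $\alpha_i(x)\ge0$. Define $z$ by $\alpha_i(z)=\min(\alpha_i(x),j)$. Every root satisfies $\alpha(z)\le\alpha(x)$ or $\alpha(z)\le-j$. By (1),
$$L_z=(L_z\cap p^jL_y)+(L_z\cap L_x).$$
Lemma 2.1 then gives $e_Jv=e_Je_zv$.

If $c_1$ bounds the heights of the roots, then $z\in\Sigma_R(y)$ by (5). So $e_zv\in\pi_R(y)$, and this space is $J$-stable. ∎

For regular semisimple $g$, write $\mathfrak g=\mathfrak s\oplus\mathfrak q$, where $\mathfrak s$ and $\mathfrak q$ are the kernel and image of $\operatorname{Ad}g-1$. Put
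$$\ell(g)=\operatorname{val}\det(1-\operatorname{Ad}g\mid\mathfrak q).$$
This is a fixed positive multiple of $-\log D^G(g)$. It is nonnegative if $g$ fixes a point of $\mathcal B$.

**Lemma 4.2.** *There is an integer $c_2\ge1$ with the following property. Let $g\in G_y$ be regular semisimple, and put $d=\lceil\ell(g)\rceil$ and $j=4d+c_2$. Then, for every $R$, the character of $\pi_R(y)$ is constant on $g\exp(p^jL_y)$.*

*Proof.* The characteristic polynomial $Q$ of $\operatorname{Ad}g$ on $\mathfrak q$ has integral coefficients. The projection onto $\mathfrak s$ is $\operatorname{pr}=Q(\operatorname{Ad}g)/Q(1)$. The inverse of $\operatorname{Ad}g^{-1}-1$ on $\mathfrak q$ is likewise $Q(1)^{-1}$ times an integral polynomial in $\operatorname{Ad}g$. Both operators have norm at most $p^d$ relative to $L_x$, for every $x$ fixed by $g$.

*Step 1.* We claim that, for a constant $c_2$ independent of $g$ and $y$,

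$$p^{c_2+d}(\mathfrak s\cap L_y)\subset L_x\qquad\text{for all }x\in\mathcal B^g. \tag{7}$$

Use the trace form of a faithful representation of $\mathbf G$. It is nondegenerate, and $\mathfrak s\perp\mathfrak q$. The lattices $L_x$ and their duals $L_x^\vee$ form finitely many conjugacy classes, so their elements have uniformly bounded eigenvalues. Elements of $\mathfrak s$ commute. Hence the pairing of $\mathfrak s\cap L_y$ with $\mathfrak s\cap L_x^\vee$ takes values in $p^{-c_2}\mathcal O_F$, for a uniform $c_2\ge1$.

The dual of $\mathfrak s\cap L_x^\vee$ in $\mathfrak s$ is $\operatorname{pr}(L_x)$. Thus $p^{c_2}(\mathfrak s\cap L_y)\subset\operatorname{pr}(L_x)\subset p^{-d}L_x$, proving (7).

*Step 2.* Write $w\in p^jL_y$ uniquely as $w=(\operatorname{Ad}g^{-1}-1)X+X'$, with $X\in\mathfrak q$ and $X'\in\mathfrak s$. Relative to $L_y$, we have $\|X\|,\|X'\|\le p^{2d}\|w\|$. Then
$$\exp(X)\,g\exp(X')\exp(-X)=g\exp(w+\beta'(w)),$$
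where $\beta'(0)=0$. By (2), $\beta'$ has Lipschitz constant at most $p^{4d-j-1}<1$. Hence $w\mapsto w+\beta'(w)$ is a bijection of $p^jL_y$. So every element of $g\exp(p^jL_y)$ is $U_y$-conjugate to an element
$$g'=g\exp X',\qquad X'\in\mathfrak s\cap p^{2d+c_2}L_y.$$

*Step 3.* The operator $\operatorname{Ad}g'$ is the identity on $\mathfrak s$ and preserves $\mathfrak q$. It is congruent to $\operatorname{Ad}g$ modulo $p^{2d+c_2}\operatorname{End}(L_y)$. Comparing characteristic polynomials shows that $g'$ is regular, with the same $\mathfrak s$ and with $\ell(g')=\ell(g)$.

By (7), applied to both elements, $\exp X'\in U_x$ for every $x$ fixed by $g$ or by $g'$. Therefore $g$ and $g'$ have the same fixed points, and act identically on $\pi^{U_x}$ at those points. Now apply (6). ∎

**Proposition 4.3.** *There is $c_3\ge1$ such that, for every $y$ and every regular semisimple $g\in G_y$,*
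$$\operatorname{tr}(g\mid\pi_R(y))=\Theta_\pi(g)\qquad\text{if }R\ge c_3(1+\ell(g)).$$

*Proof.* Take $j$ as in Lemma 4.2. Let $j'\ge j$, $J=\exp(p^{j'}L_y)$ and $R\ge c_1j'$. The two lemmas give
$$\operatorname{tr}(g\mid\pi_R(y))=\operatorname{tr}(ge_J\mid\pi_R(y))=\operatorname{tr}(ge_J\mid\pi).$$
Taking $j'=j$ shows that the left side is independent of $R\ge c_1j$. For large $j'$ the right side is $\Theta_\pi(g)$, by local constancy of the character. ∎

## 5. Proof of Theorem A

For $R\ge1$, define $f_R\in C_c^\infty(H/A)$ by
$$f_R(h)=\sum_{\tau\in H\backslash Y}\frac{(-1)^{\dim\tau}}{\operatorname{vol}(H_\tau/A)}\,\mathbf 1_{H_\tau}(h)\,\chi(h)^{-1}\operatorname{tr}(h\mid\pi_R(\tau)).$$
Here and below, a sum over a quotient runs over representatives of the orbits of simplices. Put
$$\Omega_R=\bigcup_{y\in Y}\Sigma_R(y),\qquad Y_\sigma=\{y\in Y:\sigma\subset\Sigma_R(y)\}.$$
For $y\in Y$, the set $\Sigma_R(y)$ is convex, $\theta$-stable and contains $y$. Hence Proposition 3.3 applies to $\Omega_R$. For $\sigma\subset\Omega_R$, the complex $Y_\sigma$ is finite, nonempty and convex.

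### Step 1. The integral of $f_R$

We claim that

$$\int_{H/A}f_R=\operatorname{EP}(\pi,\chi). \tag{8}$$

There are finitely many $H$-orbits of pairs $(\tau,\sigma)$ with $\tau\subset Y$ and $\sigma\subset\Sigma_R(\tau)$. Consider the sum over these orbits of
$$(-1)^{\dim\tau+\dim\sigma}\dim(V_\sigma)_{H_\tau\cap H_\sigma}.$$

First fix $\tau$ and sum over $\sigma$. By Proposition 2.2 and exactness of $H_\tau$-coinvariants, the total is
$$\sum_{\tau\in H\backslash Y}(-1)^{\dim\tau}\dim(\pi_R(\tau)\otimes\chi^{-1})_{H_\tau}=\int f_R.$$

Next fix $\sigma$ and sum over $\tau$. Since $C_\bullet(Y_\sigma;\mathbb C)\otimes V_\sigma$ resolves $V_\sigma$ over $H_\sigma$, the total is
$$\sum_{\sigma\in H\backslash\Omega_R}(-1)^{\dim\sigma}\dim(V_\sigma)_{H_\sigma}.$$
This equals $\operatorname{EP}(\pi,\chi)$ by Proposition 3.3, proving (8).

### Step 2. The limit of the orbital integrals

Let $T$ be any maximal torus of $H$. Write $T/A=T_c\times\Lambda$, with $T_c$ compact of volume 1 and $\Lambda$ free abelian. The group $\Lambda$ acts freely on simplices. Almost all $t\in T$ are regular in $G$, and we consider only such $t$.

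Unfolding $O_t(f_R)=\int_{\Lambda\backslash(H/A)}f_R(h^{-1}th)\,dh$ gives

$$O_t(f_R)=\chi(t)^{-1}\sum_{\tau\in\Lambda\backslash Y^t}(-1)^{\dim\tau}\operatorname{tr}(t\mid\pi_R(\tau)). \tag{9}$$

The sum is finite because the conjugacy class of $t$ is closed. It is empty unless the image of $t$ in $T/A$ lies in $T_c$.

Assume that it does. Then $Y^t$ is convex, and it is nonempty by the Bruhat–Tits fixed point theorem. So $\Lambda\backslash Y^t$ is a classifying space for $\Lambda$. Its Euler characteristic is 1 if $\Lambda$ is trivial, and 0 otherwise. By Proposition 4.3, for $R\ge c_3(1+\ell(t))$,

$$O_t(f_R)=\begin{cases}\chi(t)^{-1}\Theta_\pi(t)&\text{if }T/A\text{ is compact},\\0&\text{otherwise}.\end{cases} \tag{10}$$

### Step 3. A uniform bound

We claim that there are $C$ and $k$, independent of $R$ and $t$, such that

$$|O_t(f_R)|\le CR^kD^G(t)^{-1/2}. \tag{11}$$

Insert (6) in (9), and sum first over $\tau$. For $\sigma\subset\Omega_R^t$, the complex $Y_\sigma^t$ is finite, convex and nonempty, again by the fixed point theorem. Its Euler characteristic is 1. Hence
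$$O_t(f_R)=\sum_{\sigma\in\Lambda\backslash\Omega_R^t}(-1)^{\dim\sigma}\operatorname{tr}(t\mid V_\sigma).$$
The $V_\sigma$ are representations of the compact groups $H_\sigma/A$, and their dimensions are bounded. It therefore suffices to bound the number of $\Lambda$-orbits of simplices in $\Omega_R^t$.

The centraliser $\mathbf S$ of $\mathbf T$ in $\mathbf G$ is a $\theta$-stable maximal torus, with $(\mathbf S^\theta)^\circ=\mathbf T$. Let $\mathbf S^-$ be the largest subtorus of $\mathbf S/\mathbf Z$ inverted by $\theta$. Let $\Lambda'\simeq\mathbb Z^k$ be the group of values at $p$ of its $F$-rational cocharacters. The map $\mathbf T/\mathbf A\times\mathbf S^-\to\mathbf S/\mathbf Z$ is an isogeny. Thus $\Gamma=\Lambda\times\Lambda'$ embeds as a discrete cocompact subgroup of $S/Z$.

By the same unfolding as above, the number of $\Gamma$-orbits of simplices in $\mathcal B^t$ is a fixed multiple of the orbital integral at $t$, on $G/Z$, of
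$$\sum_{\sigma\in G\backslash\mathcal B}\operatorname{vol}(G_\sigma/Z)^{-1}\mathbf 1_{G_\sigma/Z}.$$
Harish-Chandra's bound on orbital integrals (see [BP, Lemma 1.9.2]) shows that this number is $O(D^G(t)^{-1/2})$.

It remains to show that each $\Gamma$-orbit meets $\Omega_R$ in $O(R^k)$ orbits of $\Lambda$. If $x\in\Omega_R$, then $x$ and $\theta x$ lie in a common $\Sigma_R(y)$. By (5), $\operatorname{dist}(x,\theta x)\le C_0R$ for a constant $C_0$. Suppose also that $\lambda x\in\Omega_R$, with $\lambda\in\Lambda'$. Since $\theta(\lambda x)=\lambda^{-1}\theta x$, we obtain
$$\operatorname{dist}(x,\lambda^2x)\le2C_0R.$$

The group $\Lambda'$ lies in a split torus of $G/Z$, and acts faithfully on an apartment as a lattice of translations. Nearest-point projection to that apartment shows that $\operatorname{dist}(x,\lambda^2x)$ is at least the length of the translation $\lambda^2$. So there are $O(R^k)$ possible $\lambda$, uniformly in $x$. This proves (11).

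### Step 4. Conclusion

By (8) and the Weyl integration formula,
$$\operatorname{EP}(\pi,\chi)=\sum_T|W(H,T)|^{-1}\int_{T_c}D^H(t)\,O_t(f_R)\,dt,$$
where $T$ runs over all conjugacy classes of maximal tori of $H$.

By (10), $O_t(f_R)$ is constant for $R\ge c_3(1+\ell(t))$. So (11) gives
$$\sup_R D^H(t)\,|O_t(f_R)|\le C'(1+\ell(t))^k\,\frac{D^H(t)}{D^G(t)^{1/2}}.$$
The last quotient is bounded on $T_c$, by coregularity. Every power of $\log(2+D^G(t)^{-1})$ is locally integrable on $T$ [BP, Lemma 1.9.3]. We may therefore let $R\to\infty$ by dominated convergence. By (10), the limit is $m_{\rm geom}(\pi,\chi)$, and the integrals defining it converge absolutely. ∎

## 6. Proof of Theorem B

Put $P_\bullet=C_\bullet(\mathcal B;\pi^{U_\bullet})$ and $\mathcal K_\bullet=C_\bullet(Y;V_\bullet)_H$. By Proposition 3.3, we must show that the finite-dimensional complex $\mathcal K_\bullet$ is exact in positive degrees.

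Let $G_1=\mathbf G_{\rm der}(F)$, and fix $o\in Y$. For each $x\in\mathcal B$ choose $g_x\in G_1$ with $\operatorname{dist}(g_xo,x)$ uniformly bounded. Put
$$\Xi_r(x,y)=\Xi(g_x^{-1}g_y)\,(1+\operatorname{dist}(x,y))^{-r}.$$
Up to bounded factors, this function is $G$-invariant and is unchanged when its arguments move a bounded distance. We evaluate it on simplices through their barycentres. Fix an invariant inner product on $\pi$. We use three estimates.

* **(a)** For every $r$, we have $\|e_yv\|\le C_r\Xi_r(x,y)\|v\|$ for all $x,y$ and all $v\in\pi^{U_x}$.
* **(b)** For every $r$ there is $r'$ such that $\sum_\sigma\Xi_{r'}(x,\sigma)\Xi_{r'}(\sigma,y)\le C_r\Xi_r(x,y)$.
* **(c)** $\sum_{\tau\subset Y}\Xi_r(o,\tau)<\infty$ for large $r$.

Estimate (a) says that the coefficients of $\pi$ are Schwartz functions modulo the centre [Wa, §III.1]. It is uniform because there are finitely many orbits of facets and each $\pi^{U_x}$ is finite-dimensional. Estimate (b) is the usual convolution estimate, which follows from [Wa, Lemmes II.1.3 and II.1.5]. Estimate (c) follows from temperedness of the pair and Lemma 3.1.

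Let $\widehat P_i$ be the space of families $c=(c_\sigma)_{\dim\sigma=i}$, with $c_\sigma\in\pi^{U_\sigma}$, that are fixed by an open subgroup of $G_1$ and satisfy $\|c_\sigma\|=O(\Xi_r(o,\sigma))$ for every $r$. These spaces form a complex of $G$-modules, with an inclusion $\iota:P_\bullet\to\widehat P_\bullet$.

### Step 1. A homotopy

We construct $G$-maps $\kappa_i:P_i\to\widehat P_{i+1}$ such that

$$\iota_i=\partial\kappa_i+\kappa_{i-1}\partial\qquad(i\ge1). \tag{12}$$

Meyer [Me] proved that the derived category of smooth tempered bornological representations of $G_1$ embeds fully faithfully in that of all smooth bornological representations. He also showed that square-integrable representations are projective in the tempered category.

The restriction $\pi|_{G_1}$ is a finite sum of square-integrable representations, and $P_\bullet$, with the fine bornology, is a projective resolution of it. Hence $\operatorname{Hom}_{G_1}(P_\bullet,\mathcal S(G_1))$ is exact in positive degrees, where $\mathcal S(G_1)$ is the Harish-Chandra Schwartz space.

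Sending $c$ to the functions $g\mapsto g^{-1}c_{g\sigma}$ identifies
$$\widehat P_i\simeq\bigoplus_{\sigma\in G_1\backslash\mathcal B,\ \dim\sigma=i}\big(\mathcal S(G_1)\otimes\pi^{U_\sigma}\big)^{G_1\cap G_\sigma}.$$
Thus $\widehat P_i$ is a direct summand of a finite sum of copies of $\mathcal S(G_1)$, and $\operatorname{Hom}_{G_1}(P_\bullet,\widehat P_i)$ is exact in positive degrees. The action of $G$ on this Hom complex is trivial on $G_1$ and on the centre, so it factors through a finite group. Taking invariants shows that $\operatorname{Hom}_G(P_\bullet,\widehat P_i)$ is exact in positive degrees.

Now set $\kappa_i=0$ for $i\ge\dim\mathcal B$, and use descending induction. If (12) holds in degree $i+1$, then $(\iota_i-\partial\kappa_i)\partial=0$. For $i\ge1$, exactness provides $\kappa_{i-1}$ satisfying (12).

### Step 2. Extending the retraction

We construct an $H$-invariant chain map
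$$\rho:\widehat P_\bullet\otimes\chi^{-1}\longrightarrow\mathcal K_\bullet$$
whose restriction to $C_\bullet(Y;V_\bullet)$ is the natural projection.

Take an iterated barycentric subdivision $\mathcal B'$ of $\mathcal B$. Send each vertex $u$ of $\mathcal B'$ to the vertex of $Y$ at which $\operatorname{mid}(u)$ has its largest barycentric coordinate, breaking ties by the canonical order. That coordinate is at least $1/(1+\dim\mathcal B)$. The map $\operatorname{mid}$ and the barycentric coordinates are uniformly Lipschitz. So, for $\mathcal B'$ fine enough, this defines an $H$-equivariant simplicial approximation of $\operatorname{mid}$.

Composing with subdivision gives an $H$-equivariant chain map $\rho_0:C_\bullet(\mathcal B;\mathbb Z)\to C_\bullet(Y;\mathbb Z)$. Each $\rho_0(\sigma)$ is a signed sum of a bounded number of simplices $\tau$. Each such $\tau$ is a face of the simplex containing $\operatorname{mid}(x)$, for some $x\in\sigma$. On $Y$, the map $\rho_0$ fixes vertices and sends each simplex to a multiple of itself. By induction on dimension, it is the identity there.

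By (4), the formula $\sigma\otimes v\mapsto\rho_0(\sigma)\otimes v$ defines a chain map $C_\bullet(\mathcal B;V_\bullet)\to C_\bullet(Y;\widetilde V_\bullet)$. Passing to coinvariants and using (3) defines $\rho$ on finite chains.

For $\tau$ and $x$ as above, (4) shows that $\tau\otimes v$ and $\tau\otimes e_{\operatorname{mid}(x)}v$ have the same class in $\mathcal K_\bullet$. Since $\chi$ is unitary, $H$ acts isometrically on $V$. For any fixed norm on $\mathcal K_\bullet$, estimate (a) therefore gives
$$\|\rho(\sigma\otimes v)\|\le C_r\|v\|\sum_{\tau\subset Y}\Xi_r(\sigma,\tau).$$
For $c\in\widehat P_i$ and large $r$, estimates (b) and (c) now give
$$\sum_\sigma\|\rho(\sigma\otimes c_\sigma)\|\le C\sum_{\tau\subset Y}\sum_\sigma\Xi_r(o,\sigma)\,\Xi_r(\sigma,\tau)<\infty.$$
So $\rho$ extends to $\widehat P_\bullet\otimes\chi^{-1}$. By absolute convergence, the extension is still an $H$-invariant chain map.

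### Step 3. Conclusion

Twist (12) by $\chi^{-1}$. The restriction of $\rho\kappa_i$ to $C_i(Y;V_\bullet)$ is $H$-invariant, so it induces a map $s_i:\mathcal K_i\to\mathcal K_{i+1}$. Applying $\rho$ to (12) yields
$$\operatorname{id}_{\mathcal K_i}=\partial s_i+s_{i-1}\partial\qquad(i\ge1).$$
Thus $\mathcal K_\bullet$ is exact in positive degrees. ∎
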